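# Metabasins and arcsine aging for Metropolis dynamics of the p-spin glass

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Metropolis and heat-bath dynamics of the Ising $p$-spin glass at any fixed temperature, from a uniform start, on exponential time scales. We show that the dynamics on metabasins converges to the scaling limit of Bouchaud's trap model when first $N\to\infty$ and then $p\to\infty$. In particular, for every sufficiently large fixed $p$ the system ages, and its spin autocorrelation follows the arcsine law up to an error that vanishes with $1/p$. For these dynamics, activated aging was previously known only for independent energies.

## 1. Introduction

The metabasin picture of glasses [He] says that configurations can be grouped into valleys between which the system moves like a trap model [Bo]. Sojourn times are set by depth, there are no reciprocating jumps, and successive sojourns are independent. Alsmeyer and Winkler [AW] constructed path-independent metabasins on a fixed finite state space as $\beta\to\infty$. They did not prove the continuous-time random walk description, their Property 5. The physical question concerns a large system at fixed temperature, where the picture predicts aging. We treat this question for the standard mean-field model of a glass.

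### The model

For $x\in\{\pm1\}^N$ and $I\in[N]^p$ write $x_I=x_{i_1}\cdots x_{i_p}$. With independent standard Gaussians $J_I$, put
$$H(x)=N^{-(p-1)/2}\sum_I J_Ix_I,\qquad \mathbb E\,H(x)H(y)=Nq(x,y)^p,\qquad q(x,y)=\frac{x\cdot y}{N}.$$
The energy is $-H$ and the Gibbs weight is $w=e^{\beta H}$. The chain $X$ starts from the uniform distribution. It jumps from $x$ to a neighbour $y$ at rate $c(x,y)/w(x)$, where
$$c(x,y)=w(x)\wedge w(y)\ \ \text{(Metropolis)}\qquad\text{or}\qquad c(x,y)=\frac{w(x)w(y)}{w(x)+w(y)}\ \ \text{(heat bath)}.$$
The symbols $\mathbb P,\mathbb E$ refer to $J$, and $\mathsf P,\mathsf E$ to the chain given $J$. Set
$$\beta_c=\sqrt{2\log2},\qquad \sigma_\alpha=\frac{\sin\pi\alpha}{\pi},\qquad \mathrm{Asl}_\alpha(u)=\sigma_\alpha\int_0^u s^{\alpha-1}(1-s)^{-\alpha}\,ds .$$

### Previous results

Earlier proofs of the arcsine law simplify either the dynamics or the landscape.

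* **Random hopping dynamics.** Here the trajectory is a simple random walk that ignores $H$, and only the holding times depend on $H$. Aging is known for the random energy model (REM) [BBG], for the $p$-spin model [BBC, BG], and for the planar Gaussian free field [CLMS].
* **Independent energies.** After work of Mathieu and Mourrat [MM] and of Černý and Wassmer [CW], Gayrard [Ga] proved the arcsine law for Metropolis dynamics of the REM. It holds at times $e^{\beta hN+o(N)}$, with $\alpha=h/\beta$, in the optimal range $0<h<\beta\wedge\beta_c$.

For Metropolis or heat-bath dynamics of the $p$-spin model, the results on exponential time scales that I know of are bottleneck and slow-mixing bounds [BJ, GJK, KW]. Simulations of small systems did not find a quantitative connection with the trap model [SC].

### Results

For odd $p$ let $\Pi(t,t')=\mathsf E\,q(X_t,X_{t'})$. For even $p$, where $H(-x)=H(x)$, let $\Pi(t,t')=\mathsf E|q(X_t,X_{t'})|$.

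**Theorem 1 (aging).** Fix $\beta>0$ and a compact set $\mathcal P\subset(0,\beta\wedge\beta_c)\times[0,\infty)$. For both dynamics,
$$\lim_{p\to\infty}\ \limsup_{N\to\infty}\ \sup_{(h,\theta)\in\mathcal P}\ \mathbb E\left|\Pi\big(e^{\beta hN},(1+\theta)e^{\beta hN}\big)-\mathrm{Asl}_{h/\beta}\Big(\frac1{1+\theta}\Big)\right|=0 .$$

The limit $N\to\infty$ is taken first, so each trap contains exponentially many correlated configurations. The range of $h$ is Gayrard's full range. For $\beta\ge\beta_c$ it reaches up to the equilibration scale, since Lemma 3 below bounds the relaxation time by $e^{\beta\beta_cN+o(N)}$. I do not prove that an exact limit exists at fixed $p$, and small $p$ is not covered.

Theorem 1 follows from a description of the process. For odd $p$ let $V=\{\pm1\}^N$. For even $p$ let $V$ be its quotient by $x\sim-x$, to which the chain projects. Given $h$, a **metabasin** is a connected component $C$ of $\{x\in V:H(x)\ge hN/2\}$. Its **lifetime** $\tau(C)$ is its Gibbs weight times an effective resistance, defined in Section 2. Neither depends on the trajectory.

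The limit object is the following. Let $(u_i,r_i)$ be a Poisson process on $(0,\infty)^2$ with intensity $du\,\sigma_\alpha r^{-1-\alpha}dr$, and let $\mathbf e_i$ be independent standard exponentials. Trap $i$ has lifetime $r_i$ and is occupied for time $r_i\mathbf e_i$. The process $S(u)=\sum_{u_i\le u}r_i\mathbf e_i$ is an $\alpha$-stable subordinator. Let $I(s)$ be the jump interval of $S$ containing $s$, and let $r(s)$ be the corresponding lifetime.

**Theorem 2 (trap model limit).** Let $N\to\infty$ along any sequence, with $p=p_N\to\infty$ and $p\le\log N$. Let $h=h_N\to\alpha\beta\in(0,\beta\wedge\beta_c)$ and $t=e^{\beta hN}$. Let $s_{i,N}\to s_i>0$ for $1\le i\le m$, and put $x_i=X_{s_{i,N}t}$.

The time axis can be cut into random intervals so that, with $I_i$ the interval containing $s_{i,N}t$, the following hold under $\mathsf P$, in $\mathbb P$-probability.

(a) With probability tending to one, $x_i$ lies in a metabasin $C_i$ of diameter at most $2N/p$, $H(x_i)=hN+o(N)$, and $X$ spends all but $o(t)$ of the interval $I_i$ in $C_i$.

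(b) $(I_i/t,\tau(C_i)/t)_{i\le m}$ converges in law to $(I(s_i),r(s_i))_{i\le m}$, jointly with the indicators $1\{I_i=I_j\}$.

(c) $|q(x_i,x_j)|-1\{I_i=I_j\}\to0$ in probability.

This gives the continuous-time random walk description sought in [AW], with no reciprocating jumps visible on scale $t$. If $s_1<\dots<s_m$, equal entries of $C_1,\dots,C_m$ are consecutive with high probability. The path-dependent rule of [He] cuts a trajectory whenever past and future are disjoint. Applied to this sequence, it therefore returns the same metabasins.

**Proof of Theorem 1 from Theorem 2.** If Theorem 1 fails, the error stays bounded below along some $p_j\to\infty$, $N_j\ge e^{p_j}$ and $(h_j,\theta_j)\to(h,\theta)$. By Theorem 2, $\Pi$ converges along this sequence to the probability that $I(1)=I(1+\theta)$. This probability is $\mathrm{Asl}_\alpha(1/(1+\theta))$ by the arcsine law for stable subordinators [Be, Ch. III], a contradiction. ∎

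### Method

For the REM, a trap's depth is independent of its surroundings. Here it is not, and we can estimate escape rates only up to factors $e^{o(N)}$, whereas aging depends on factors of order one. Two arguments get around this.

1. Gaussian integration by parts gives a Stein equation for the empirical law of the lifetimes, which identifies this law without computing any lifetime (Section 4). This is in the spirit of the Ghirlanda–Guerra identities [GG].
2. A bound on the response of electrical flows to a change of $H$ gives a differential inequality across time scales. It shows that leaving one deep trap does not lead quickly to another (Section 5).

The use of truncated weights and blocks follows [CW, Ga]. The path method of Lemma 3 goes back, for the REM, to [FIKP].

## 2. The electrical network

We work with $p\to\infty$, $p\le\log N$ and $N$ large. In Sections 2–5, $h$ ranges over a compact subset of $(0,\beta\wedge\beta_c)$, $t=e^{\beta hN}$ and $\alpha=h/\beta$. All estimates are uniform in $h$ and in the vertices involved. The constant $c_0>0$ may change from line to line. Put
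$$\delta=p^{-1/2},\qquad\eta=e^{-\sqrt p},\qquad\varepsilon=p^{-1/10},\qquad\gamma=\varepsilon^{1/8},\qquad\kappa=\gamma^{1/2}.$$

Let $\varphi_x(y)=q(x,y)^p$. Let $d(x,y)=N(1-|q(x,y)|)/2$, the Hamming distance from $x$ to $\{y,-y\}$. Write $B(x)$ and $B^+(x)$ for the closed $d$-balls in $V$ of radii $\delta N$ and $2\delta N$. A Hamming ball of radius $rN$ has at most $e^{Nr\log(e/r)}$ points, so $|B^+(x)|\le e^{\varepsilon N}$. Also $|\varphi_x(y)|\le\eta$ whenever $d(x,y)\ge\delta N/2$.

Give the edges of $V$ the conductances $c$. Add a vertex $\dagger$, joined to each $x$ by a *killing edge* of conductance
$$k(x)=e^{-\varepsilon N}\min\{1,e^{N^{3/4}}w(x)\}\le w(x).$$
All functions vanish at $\dagger$. Orient the edges arbitrarily, and let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $\ell^2(c)$ on all edges. Define the Laplacian $L$ by
$$\mathcal E(f,f')=\langle\nabla f,\nabla f'\rangle=\sum_{x\in V}f(x)Lf'(x).$$
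Let $\mathcal E_0$ be the same form without the killing edges. Put $g=L^{-1}$, $g_x=g(x,\cdot)$, $G_x=g(x,x)$ and $f_x=g_x/G_x$.

We use these standard facts [LP, Ch. 2–3]. The kernel $g$ is symmetric, $0\le f_x\le1$, and
$$\|\nabla g_x\|^2=G_x,\qquad \frac1{G_x}=\min_{f(x)=1}\mathcal E(f,f),\qquad\sum_yg(x,y)k(y)=1,\qquad c(e)|\nabla g_x(e)|\le1.\tag{1}$$
The last inequality says that a unit current sends at most one unit through each edge. The third identity gives $G_x\le1/k(x)$.

The lifetime of a metabasin is $\tau(C)=w(C)G_{x_C}$, where $x_C$ maximizes $H$ on $C$. We need a version that depends continuously on $H$. Define
$$M(x)=w(B^+(x)),\qquad\tau(x)=M(x)G_x,\qquad\xi(x)=\frac t{t+\tau(x)},\qquad a(x)=\frac{w(x)}{t+\tau(x)},$$
$$Z=\sum_xa(x),\qquad\pi=\frac aZ,\qquad b(x)=a(x)G_x,\qquad v=\sum_xa(x)g_x=\sum_xb(x)f_x .$$
For crude bounds we use
$$\mu(x)=1\wedge\frac{w(x)}t,\qquad\Gamma=e^{\varepsilon N}\Big(1+\max_x\frac1{G_x}\Big)\Big(1+\frac{\max|H|}N\Big).$$
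Since $a(x)\le\min\{w(x)/t,1/G_x\}$, we have $a\le\Gamma k$. Also $b(y)\le w(y)/M(y)$, and $B(x)\subset B^+(y)$ for $y\in B(x)$. Hence
$$a\le\Gamma\mu,\qquad v\le\Gamma,\qquad\sum_{y\in B(x)}b(y)\le1.\tag{2}$$

**Derivatives.** Regard these quantities as functions of $H\in\mathbb R^V$. They are locally Lipschitz, and almost surely $C^1$ near the actual $H$. Write $\partial_\psi$ for the derivative in direction $\psi\in\mathbb R^V$, and $\partial_x=\partial_{\varphi_x}$. For every edge,
$$\partial_\psi\log c(e)=\beta\tilde\psi(e),\qquad\tilde\psi(e)=\sum_{z\in e\cap V}\omega_e(z)\psi(z),$$
where the weights $\omega_e\ge0$ have sum at most one and do not depend on $\psi$. Differentiating $g=L^{-1}$ gives
$$\partial_\psi g(x,y)=-\beta\langle\tilde\psi\nabla g_x,\nabla g_y\rangle.\tag{3}$$
In particular, the $\psi$-derivatives of $\log G_x$, $\log\tau(x)$, $\log a(x)$ and $\log Z$ are always $O(\|\psi\|_\infty)$.

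## 3. The landscape

**Lemma 3.** For $2\le p\le\log N$, with probability tending to one, every $f:V\to\mathbb R$ satisfies
$$\min_{u\in\mathbb R}\sum_x(w(x)\wedge1)(f(x)-u)^2\le e^{N^{0.98}}\mathcal E_0(f,f).$$

*Proof.* By lifting $f$, we may work on the cube. Put $H_x(z)=H(z)-\varphi_x(z)H(x)$. On the Hamming sphere $\{z:q(x,z)=q_0\}$, this field has covariance $N(q(z,z')^p-q_0^{2p})$. For independent uniform points $z,z'$ of the sphere, $q(z,z')$ has mean $q_0^2$ and variance at most $4/N$. So the average absolute covariance is at most $2p\sqrt N$.

The sphere average of $|H_x|$ is therefore a Lipschitz function of $J$ with squared constant at most $2p\sqrt N$. Its mean is at most $\sqrt N$. Also $\operatorname{Var}(H(z)-H(z'))\le4pN^{0.9}$ at Hamming distance at most $N^{0.9}$. By Gaussian concentration and union bounds, with probability tending to one:

* all these sphere averages are at most $N^{0.8}$;
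* all these increments are at most $N^{0.97}$ in absolute value;
* $\max|H|\le2N$.

Choose $y$ uniformly, and join each $x$ to $y$ by a uniformly random geodesic $P_x$. Call $P_x$ *good* if its length is at most $N/2+N^{0.6}$ and $|H_x|\le N^{0.95}$ at every $\lfloor N^{0.9}\rfloor$-th vertex. Given the length, each vertex is uniform on its sphere. By Markov's inequality, $P_x$ is good with probability $1-o(1)$, uniformly in $x$.

Along a good path, $H\ge(H(x)\wedge0)-2N^{0.97}$. With $\nu=w\wedge1$, its edges therefore satisfy $\nu(x)\le2e^{2\beta N^{0.97}}c(e)$. Let $D_x$ be the expectation of $1\{P_x\text{ good}\}\sum_{e\in P_x}\nabla f(e)^2$. Any two paths are both good with probability at least $1/2$, so
$$(f(x)-f(x'))^2\le4N(D_x+D_{x'}).$$
Multiply by $\nu(x)\nu(x')/(2\nu(V))$ and sum. This bounds the left side of the lemma by $4N\sum_x\nu(x)D_x$. By symmetry, the expected number of paths $P_x$ through any given edge is one. The claim follows. ∎

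Call $x$ **regular** if $|H(y)-hN\varphi_x(y)|\le\gamma N$ for all $y\in B^+(x)$.

**Lemma 4.** Every fixed moment of $\Gamma$ is $e^{O(\varepsilon)N}$. There is an event $\Omega=\Omega(h)$ with $\mathbb E[\Gamma^2;\Omega^c]=o(1)$ on which:

1. $\Gamma\le e^{O(\varepsilon)N}$ and $\max|H|\le2N$;
2. $Z=|V|\exp(-h^2N/2+O(\varepsilon^{1/3})N)$;
3. $\sum_{x\text{ irregular}}\mu(x)\le e^{-c_0\gamma^2N}Z$;
4. $\pi\otimes\pi(|q|>\gamma)=o(1)$.

*Proof.* We prove the moment bound, and show that each item fails with probability at most $e^{-c_0\varepsilon^{2/3}N}$. Cauchy–Schwarz then gives $\mathbb E[\Gamma^2;\Omega^c]=o(1)$.

*Item 1 and the moments.* Let $m=\lfloor p^{1/4}\rfloor$. Consider the Hamming spheres about $x$ of radii $j\lceil\delta N\rceil$, $1\le j\le m$. They lie in a ball with $e^{o(\varepsilon^2)N}$ points. If we pick one point on each sphere, the sum of their $H$-values has variance at most $N(m+m^2\eta)\le2mN$. So the probability that, for some $x$, every sphere contains a point with $H>\varepsilon N$ is at most
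$$2^N\exp\big(o(m\varepsilon^2N)-m\varepsilon^2N/4\big).$$
This is superexponentially small, because $m\varepsilon^2\to\infty$.

Outside this event, each $x$ has a sphere on which $H\le\varepsilon N$. Using the indicator of the corresponding ball in (1) gives $1/G_x\le e^{O(\varepsilon)N}$. On the exceptional event use $1/G_x\le Nw(x)+1$, whose maximum has moments $e^{O(N)}$. A Gaussian union bound handles $\max|H|$.

*First moments.* Since $0<h<\beta$,
$$\mu(x)\le\exp\big(h(H(x)-hN)-c_0|H(x)-hN|\big).$$
Hence
$$\mathbb E\mu(x)\le e^{-h^2N/2},\qquad\mathbb E\mu(x)\mu(y)\le e^{-h^2N(1-\varphi_x(y))}.\tag{4}$$
The variables $H_x(y)$ are independent of $H(x)$ and have variance at most $N$. If $x$ is irregular, then $|H(x)-hN|>\gamma N/2$, or $|H_x(y)|>\gamma N/2$ for some $y\in B^+(x)$. Therefore
$$\mathbb E[\mu(x);x\text{ irregular}]\le e^{-h^2N/2}\big(e^{-c_0\gamma N}+2e^{\varepsilon N-\gamma^2N/8}\big).\tag{5}$$

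*Item 2.* The upper bound follows from (2), (4) and Markov's inequality. For the lower bound put $s=\varepsilon^{1/3}$, $u=h+s$ and $\mathcal N_u=\#\{H\ge uN\}$. Then $\mathbb E\mathcal N_u\ge|V|e^{-u^2N/2}/N\ge e^{c_0N}$. Separating the pairs with $y\in B(x)$ gives
$$\mathbb E\mathcal N_u^2\le e^{\varepsilon N}\mathbb E\mathcal N_u+|V|^2e^{-u^2N/(1+\eta)}\le e^{\varepsilon N}(\mathbb E\mathcal N_u)^2.$$

Let $j=\lceil\mathbb E\mathcal N_u/2\rceil$. By Paley–Zygmund, the $j$-th largest value of $H$ is at least $uN$ with probability at least $e^{-\varepsilon N}/4$. This value is $\sqrt N$-Lipschitz in $J$. Since $s^2\gg\varepsilon$, concentration shows that its mean is at least $(u-s/2)N$. So it is at least $hN$, except with probability $e^{-s^2N/8}$.

For a large constant $A$, Markov's inequality gives $e^{\varepsilon N}\mathcal N_{h+As}\le j/2$, except with probability $e^{-sN}$. Then at least $j/2$ points satisfy $H(x)\ge hN$ and $\max_{B^+(x)}H\le(h+As)N$. Each has $G_x\le e^{\varepsilon N}$, hence $a(x)\ge e^{-O(s)N}$. This proves item 2.

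*Items 3 and 4.* Item 3 follows from (5), item 2 and Markov's inequality, since $\gamma^2\gg s$. By (4) and Hoeffding's inequality,
$$\mathbb E\sum_{|q(x,y)|>\gamma}\mu(x)\mu(y)\le e^{\varepsilon N}|V|e^{-h^2N/2}+2|V|^2e^{-\gamma^2N/2-h^2N(1-\eta)}.$$
Item 4 follows in the same way. ∎

We will use two consequences on $\Omega$. First, the $\pi$-mass of the irregular points is $o(1)$ even after multiplication by any fixed power of $\Gamma$. Second, $\pi(B(z))\le e^{-c_0N}$ for every $z$, because $h<\beta_c$. Thus, for any coefficients $U(x)$,
$$\Big\|\sum_x\pi(x)U(x)\varphi_x\Big\|_\infty\le\eta\sum_x\pi(x)|U(x)|+e^{-c_0N}\|U\|_\infty.\tag{6}$$

**Lemma 5.** On $\Omega$, let $x,y$ be regular and let $C=C(x)$ be the metabasin of $x$.

(a) $C$ lies within graph distance $N/p$ of $x$, and $w(B^+(x)\setminus C)\le te^{-c_0N}$. Each of $w(x)$, $M(x)$, $\tau(x)$ equals $te^{O(\gamma)N}$.

(b) Any two points of $C$ are joined by a path of total resistance at most $e^{-c_0N}$. Moreover, $\tau(C)=(1+o(1))\tau(x)$.

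(c) Let $\mathcal K_x=\{e:|\tilde\varphi_x(e)|>\kappa\}$. Then $\sum_{e\in\mathcal K_x}c(e)\nabla g_y(e)^2\le e^{-c_0\kappa N}$. Hence $\|\tilde\varphi_x\nabla g_y\|^2=o(G_y)$.

(d) $\partial_x\log\tau(x)=\beta+o(1)$ and $\partial_x\log a(x)=\beta\xi(x)+o(1)$. If $y\notin B(x)$, then $\partial_x\log a(y)=o(1)$.

*Proof.* Note that $e^{-O(\varepsilon)N}\le G_z\le e^{\varepsilon N}$ whenever $H(z)\ge0$.

(a) The sets $\{\varphi_x\ge2/3\}$ and $\{\varphi_x\ge1/3\}$ are graph balls about $x$ of radius at most $N/p$. By regularity, $C$ contains the first and cannot leave the second. On $B^+(x)\setminus C$ we thus have $H\le(2h/3+\gamma)N$. The claims follow.

(b) The set $C$ is connected and has at most $e^{\varepsilon N}$ points. Its edges have conductance at least $e^{\beta hN/2}/2$. This gives the path. By the current bound in (1), for $z\in C$,
$$0\le G_x-g(x,z)\le e^{-c_0N},\qquad0\le G_z-g(x,z)\le e^{-c_0N}.\tag{7}$$
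So $G_z/G_x\to1$. Also $w(C)/M(x)\to1$ by (a).

(c) An edge of $\mathcal K_x$ has an endpoint $z$ with $|\varphi_x(z)|>\kappa$, so $z\in B(x)$. There are at most $(N+1)e^{\varepsilon N}$ such edges. Recall that $\gamma\ll\kappa$, and note that $\varphi_x$ changes by at most $2p/N$ between neighbours.

If $\varphi_x(z)>\kappa$, the edge is not a killing edge, since $k(z)$ is then locally constant in $H$. Both its endpoints have $H\ge h\kappa N/2$. By (1),
$$c(e)\nabla g_y(e)^2\le1/c(e)\le2e^{-\beta h\kappa N/2}.$$
If $\varphi_x(z)<-\kappa$, then $c(e)\le w(z)\le e^{-\beta h\kappa N/2}$, while $|\nabla g_y|\le G_y\le e^{\varepsilon N}$. Summing proves the first claim. Edges outside $\mathcal K_x$ contribute at most $\kappa^2G_y$ to $\|\tilde\varphi_x\nabla g_y\|^2$, which proves the second.

(d) By (3) and (c), $\partial_x\log G_y=o(1)$, including when $y=x$. Next, $\partial_x\log M(y)$ is $\beta$ times the $w$-average of $\varphi_x$ over $B^+(y)$. For $y=x$, regularity puts all but an $o(1)$ fraction of this weight on $\{\varphi_x\ge1-\kappa\}$. For $y\notin B(x)$, all but an $o(1)$ fraction lies on $C(y)$, where $|\varphi_x|\le\eta$. Finally use
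$$\partial_x\log a(y)=\beta\varphi_x(y)-(1-\xi(y))\,\partial_x\log\tau(y).\qquad∎$$

## 4. The law of the lifetimes

Write $\pi[F]=\sum_x\pi(x)F(x)$. For fixed $N$, all functionals below and their gradients grow at most exponentially in $|J|$, so Gaussian integration by parts applies.

**Lemma 6.** Let $U(x)$, $x\in V$, be such functionals, with $|U(x)|=O(\Gamma)$. Then
$$\beta\,\mathbb E\,\pi[(\alpha-\xi)U]=\mathbb E\sum_x\pi(x)\,\partial_xU(x)+o(1)\big(1+\mathbb E\,\pi[|U|]\big).$$

*Proof.* Apply $\mathbb E[H(x)F]=N\,\mathbb E\,\partial_xF$ to $F=\pi(x)U(x)$, and sum over $x$:
$$\mathbb E\sum_x\pi(x)U(x)\Big(\frac{H(x)}N-\partial_x\log a(x)\Big)=\mathbb E\sum_x\pi(x)\partial_xU(x)-\mathbb E\,\partial_\psi\log Z,$$
where $\psi=\sum_x\pi(x)U(x)\varphi_x$.

On $\Omega$, the bracket equals $\beta(\alpha-\xi(x))+o(1)$ for regular $x$, by Lemma 5(d). Irregular points contribute $o(1)$. The term $\partial_\psi\log Z$ is $O(\|\psi\|_\infty)$, which (6) controls. Off $\Omega$, the left integrand and $\partial_\psi\log Z$ are $O(\Gamma^2)$, and Lemma 4 applies. ∎

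**Proposition 7.** Suppose $h/\beta$ converges, and denote its limit again by $\alpha$. The law of $\tau(x)/t$ under $\pi$ converges weakly on $(0,\infty)$, in probability, to the probability measure
$$\rho(dr)=\sigma_\alpha\,\frac{r^{-\alpha}}{1+r}\,dr .$$

*Proof.* Put $\Lambda=\log(\tau/t)$, so that $\xi=1/(1+e^\Lambda)$. Let $f$ be smooth with $f'$ compactly supported, and set
$$\Phi=\pi\big[f'(\Lambda)+(\xi-\alpha)f(\Lambda)\big].$$
This functional is bounded, and $\partial_\psi\Phi=O(\|\psi\|_\infty)$. Take $U(x)=\Phi f(\Lambda(x))$. With $\psi=\sum_x\pi(x)f(\Lambda(x))\varphi_x$,
$$\sum_x\pi(x)\partial_xU(x)=\partial_\psi\Phi+\Phi\sum_x\pi(x)f'(\Lambda(x))\,\partial_x\Lambda(x).$$
This is always bounded. On $\Omega$ it equals $\beta\Phi\,\pi[f'(\Lambda)]+o(1)$, by (6) and Lemma 5(d). Lemma 6 now gives $\mathbb E\Phi^2\to0$.

Pass to a subsequence on which $\Phi\to0$ almost surely for a countable $C^1$-dense family of $f$. Every limit point of the law of $\Lambda$ on $[-\infty,\infty]$ then integrates $f'+(\xi-\alpha)f$ to zero for all such $f$.

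Taking $f$ compactly supported shows that the restriction of the limit to $\mathbb R$ is a multiple of $e^{(1-\alpha)\lambda}(1+e^\lambda)^{-1}d\lambda$. This measure satisfies the identity for all our $f$. So the masses $m_\pm$ at $\pm\infty$ satisfy
$$(1-\alpha)m_-f(-\infty)=\alpha\,m_+f(+\infty)$$
for all $f$. Hence $m_\pm=0$. Substituting $r=e^\lambda$ gives $\rho$. ∎

## 5. Distinct traps are not visited together

Define
$$v^\circ(x)=\sum_{y\notin B(x)}g(x,y)a(y),\qquad R=\pi[v^\circ],\qquad Q=\|\nabla v\|^2=\sum_xa(x)v(x).$$
The quantity $R$ will bound the chance of finding a second deep trap soon after the first. By (2), $R\le\Gamma$ and $Q\le Z(1+R)$.

The next lemma says that deepening a trap has little effect, on average, on its connection to the other traps. The difficulty is that $\varphi_x$ is nonlocal and exponentially many flows overlap.

**Lemma 8.** Let $W=\sum_xa(x)\tilde\varphi_x\nabla g_x$. Always $\|W\|^2\le Q$. On $\Omega$, $\|W\|^2=o(Z+Q)$.

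*Proof.* We have $\tilde\varphi_x(e)=N^{-p}\sum_Ix_Ie_I$, where $e_I=\sum_z\omega_e(z)z_I\in[-1,1]$. For any functions $F_x$, Jensen's inequality therefore gives
$$\Big\|\sum_x\tilde\varphi_x\nabla F_x\Big\|^2\le N^{-p}\sum_I\Big\|\sum_xx_I\nabla F_x\Big\|^2=\sum_{x,y}\varphi_x(y)\,\mathcal E(F_x,F_y).\tag{8}$$
Taking $F_x=a(x)g_x$ proves $\|W\|^2\le Q$. It also shows that the irregular part of $W$ has squared norm at most $\sum_{x\text{ irregular}}a(x)v(x)$, which is $o(Z)$ on $\Omega$.

From now on, sums run over regular points. Write $a(x)g_x=b(x)f_x$, and split $f_x$ into $f_x^-=f_x\wedge\kappa$ and $f_x^+=(f_x-\kappa)_+$.

*The part $f^-$.* A minimum of superharmonic functions is superharmonic, so $Lf_x^-\ge0$. The total mass of $Lf_x^-$ is $\sum kf_x^-\le\sum kf_x=1/G_x$. Consequently
$$0\le\mathcal E(f_x^-,f_y^-)\le\frac\kappa{G_x},\qquad\mathcal E(f_x^-,f_y^-)\le\mathcal E(f_x^-,f_y)\le\mathcal E(f_x,f_y).$$
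In (8), use the first bound for $y\in B(x)$ and the second for the other $y$. With (2), this gives
$$\Big\|\sum_xb(x)\tilde\varphi_x\nabla f_x^-\Big\|^2\le\kappa Z+\eta Q.$$

*The part $f^+$.* Let $\bar f(e)$ be the mean of $f$ at the two endpoints of $e$. We have $|\nabla f_x^+|\le|\nabla f_x|$, and $\nabla f_x^+(e)=0$ unless $\bar f_x(e)\ge\kappa/2$. The points $x$ with this last property have total $b$-weight at most $2\bar v(e)/\kappa$. Cauchy–Schwarz on each edge gives
$$\Big\|\sum_xb(x)\tilde\varphi_x\nabla f_x^+\Big\|^2\le\frac2\kappa\sum_xb(x)\sum_ec(e)\,\bar v(e)\,\tilde\varphi_x(e)^2\,\nabla f_x(e)^2.\tag{9}$$
The product rule $\nabla(vf)=\bar v\nabla f+\bar f\nabla v$ and the identity $Lv=a$ yield
$$\frac{v(x)}{G_x}=\mathcal E(f_x,vf_x)=\sum_ec(e)\bar v(e)\nabla f_x(e)^2+\frac12\sum_{z\in V}a(z)f_x(z)^2 .$$
So the terms of (9) with $e\notin\mathcal K_x$ contribute at most $2\kappa\sum_xa(x)v(x)\le2\kappa Q$. By Lemma 5(c), the others contribute at most $2\kappa^{-1}\Gamma^2e^{-c_0\kappa N}Z=o(Z)$. ∎

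**Proposition 9.** $\mathbb ER\to0$.

*Proof.* We first show that
$$\mathbb E\,\pi[\xi v^\circ]=\alpha\,\mathbb ER+o(1)(1+\mathbb ER),\qquad\mathbb E\big[R\,\pi[\xi]\big]=\alpha\,\mathbb ER+o(1)(1+\mathbb ER).\tag{10}$$
By (3),
$$\begin{aligned}\sum_xa(x)\partial_xv^\circ(x)={}&-\beta\langle W,\nabla v\rangle+\beta\sum_x\sum_{y\in B(x)}a(x)a(y)\langle\tilde\varphi_x\nabla g_x,\nabla g_y\rangle\\&+\sum_x\sum_{y\notin B(x)}a(x)a(y)g(x,y)\,\partial_x\log a(y).\end{aligned}$$
We estimate the three terms on $\Omega$.

* The first is $o(1)Z(1+R)$, by Lemma 8.
* For the second, put $\lambda_x=\|\tilde\varphi_x\nabla g_x\|^2/G_x\le1$. Each summand is bounded in absolute value by $(a(x)\lambda_xb(y))^{1/2}(a(y)b(x))^{1/2}$. By Cauchy–Schwarz and (2), the double sum is at most $Z\,\pi[\lambda]^{1/2}$. This is $o(Z)$ by Lemma 5(c).
* In the third, regular pairs contribute $o(1)ZR$, by Lemma 5(d). The other pairs contribute $O(\sum_{x\text{ irregular}}a(x)v(x))=o(Z)$.

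Off $\Omega$, the same estimates without the small factors give $O(Z\Gamma)$. Lemma 6 with $U=v^\circ$ proves the first half of (10).

The same decomposition, with one direction $\psi$ in place of all the $\varphi_x$, shows that $|\partial_\psi R|=O(\|\psi\|_\infty)(1+R)$ always. For $\psi=\sum_x\pi(x)\varphi_x$, (6) gives $\|\psi\|_\infty=o(1)$ on $\Omega$. Lemma 6 with $U(x)\equiv R$ proves the second half.

Now vary $t$. The quantities $g$ and $\tau(x)$ do not depend on $t$, and $d\log a/d\log t=-\xi$. Hence
$$\frac{dR}{d\log t}=-2\pi[\xi v^\circ]+R\,\pi[\xi].$$
The estimates (10) hold uniformly for $\log t\in[\beta hN/2,\beta hN]$, with $\alpha=\log t/(\beta^2N)$. On this interval they give
$$\frac{d\,\mathbb ER}{d\log t}\le-c_0\,\mathbb ER+o(1).$$
At the left endpoint, $\mathbb ER\le\mathbb E\Gamma\le e^{O(\varepsilon)N}$. By Gronwall's inequality, at the right endpoint $\mathbb ER\le e^{O(\varepsilon)N-c_0N}+o(1)\to0$. ∎

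## 6. Proof of Theorem 2

By passing to subsequences, we may fix a sequence of environments for which:

* $\Omega$ and the conclusions of Lemma 3 and Proposition 7 hold;
* $R\to0$;
* the fraction of points with $\beta H<-N^{3/4}$ tends to zero.

Then $\bar k=k/k(V)$ is within $o(1)$ of the uniform law in total variation. So we may start $X$ from $\bar k$. Put $n=k(V)/Z$. By Lemma 4, $n$ grows exponentially in $N$.

Place marks on the time axis at rate $k(X_s)/w(X_s)$. They do not affect $X$. They cut its path into **blocks**, whose time intervals are the intervals in the theorem. Let $\zeta$ be the time of the first mark. The expected time at $y$ before $\zeta$, starting from $x$, is $g(x,y)w(y)$.

The positions at successive marks form a Markov chain with kernel $K(x,y)=g(x,y)k(y)$, reversible for $\bar k$. Lemma 3 gives
$$k(V)\operatorname{Var}_{\bar k}(f)\le e^{-\varepsilon N/2}\mathcal E_0(f,f).\tag{11}$$
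Since $K=L^{-1}k$, its nontrivial eigenvalues lie in $[0,e^{-\varepsilon N/2}]$.

If $T$ is the time spent in a set $A$ before $\zeta$, the Markov property gives
$$\mathsf E_x[1-e^{-T/t}]=\sum_{y\in A}g(x,y)\frac{w(y)}t\,\mathsf E_ye^{-T/t}.\tag{12}$$

### Step 1. A block started in a trap

Let $x$ be regular and $C=C(x)$. Let $T_{\rm in}$ and $T_{\rm out}$ be the times spent inside and outside $C$ before $\zeta$. Write $w(y)\ell_y$ for the time spent at $y$ before $\zeta$. Under $\mathsf P_x$, the variable $\mathbf e=\ell_x/G_x$ is standard exponential.

Kac's formula $\mathsf E_x\ell_y\ell_{y'}=(g(x,y)+g(x,y'))g(y,y')$ and (7) give, for $y\in C$,
$$\mathsf E_x(\ell_y-\ell_x)^2=2g(x,y)\big(G_y-g(x,y)\big)+2G_x\big(G_x-g(x,y)\big)\le e^{-c_0N}.$$
With Lemma 5(a), this implies
$$\mathsf E_x|T_{\rm in}-\tau(x)\mathbf e|\le te^{-c_0N}.\tag{13}$$

For any $y$, let $T_y$ be the time spent in $B(y)$ before $\zeta$, and put $\hat a(y)=(w(y)/t)\,\mathsf E_ye^{-T_y/t}$. Then
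$$\hat a(y)\le(1+o(1))\,a(y)\ \text{ for regular }y,\qquad\hat a(y)\le\Gamma\mu(y)\ \text{ for all }y.\tag{14}$$
The first bound follows from (13) and $\xi(y)\ge e^{-O(\gamma)N}$. The second follows from $T_y\ge w(y)\ell_y$.

Apply (12) to $T_{\rm out}$. The points of $B^+(x)\setminus C$ contribute $o(1)$. For $y\notin B^+(x)$, the ball $B(y)$ misses $C$, so $T_{\rm out}\ge T_y$. Therefore
$$\sum_{x\text{ regular}}\pi(x)\,\mathsf E_x[1-e^{-T_{\rm out}/t}]\le o(1)+2R+\frac1Z\sum_{y\text{ irregular}}v(y)\hat a(y)\longrightarrow0.$$

For fixed $D>1$, let $\mathcal G$ be the set of regular $x$ such that $\tau(x)/t\in[1/D,D]$ and $\mathsf E_x[1-e^{-T_{\rm out}/t}]\le\epsilon'_N$. If $\epsilon'_N\to0$ slowly enough, Proposition 7 gives $\pi(\mathcal G^c)\to\rho_D:=1-\rho([1/D,D])$. Uniformly in $x\in\mathcal G$,
$$T_{\rm out}/t\to0\quad\text{and}\quad(\zeta-\tau(x)\mathbf e)/t\to0\qquad\text{in }\mathsf P_x\text{-probability}.\tag{15}$$
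By (14),
$$\sum_{x\notin\mathcal G}\frac{w(x)}{tZ}\,\mathsf E_xe^{-\zeta/t}\le\rho_D+o(1).\tag{16}$$
Note that $\rho_D\to0$ as $D\to\infty$.

### Step 2. A stationary block

Let $C^*$ be the metabasin in which a block spends the most time. Record the triple
$$\Delta=\big(z,\ \tau(C^*)/t,\ \text{fraction of the block spent outside }C^*\big),\qquad z=\zeta/t,$$
in $(0,\infty)\times[0,\infty]\times[0,1]$. If no metabasin is visited, record $(z,0,1)$.

Start a block from $\bar k$, and distinguish a time in $[0,\zeta)$ according to Lebesgue measure. The event that the position at this time is $x$ has mass $w(x)/k(V)$, by (1). By detailed balance, given this event, the future and the reversed past are independent blocks with law $\mathsf P_x$. Thus
$$n\,\mathsf E_{\bar k}\Psi(\Delta)=\sum_x\frac{w(x)}{tZ}\,\mathsf E_x\otimes\mathsf E_x\Big[\frac{\Psi(\Delta)}z\Big],\qquad\frac{w(x)}{tZ}=\pi(x)\Big(1+\frac{\tau(x)}t\Big),\tag{17}$$
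where $\Delta$ on the right refers to the two blocks glued together.

Let $\Psi$ be continuous with compact support. Then $|\Psi|/z=O(e^{-z})$, so (16) controls the terms with $x\notin\mathcal G$. For $x\in\mathcal G$ use (15), Lemma 5(b) and Proposition 7. Let $D\to\infty$, and recall that a sum of two standard exponentials has density $se^{-s}$. We obtain
$$n\,\mathsf E_{\bar k}\Psi(\Delta)\longrightarrow\sigma_\alpha\int_0^\infty r^{-1-\alpha}\,\mathsf E\Psi(r\mathbf e,r,0)\,dr=:\int\Psi\,d\mathfrak m.\tag{18}$$

Similarly, (12), (15) and (16) give
$$n\,\mathsf E_{\bar k}[1-e^{-z}]=\sum_x\frac{w(x)}{tZ}\,\mathsf E_xe^{-\zeta/t}\longrightarrow1=\int(1-e^{-z})\,d\mathfrak m.\tag{19}$$
Together, (18) and (19) show that no mass escapes to $z=0$ or $z=\infty$:
$$\lim_{\iota\downarrow0}\limsup_N\ n\,\mathsf E_{\bar k}\big[z\wedge1;\ z\notin[\iota,1/\iota]\big]=0.\tag{20}$$

### Step 3. Poisson convergence

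Let $\chi(y)=\mathsf E_y[1-e^{-\zeta/t}]$. By (12), $L\chi\ge0$. Since $\chi\le1$, we get $\mathcal E(\chi,\chi)\le\sum L\chi=\sum k\chi$. Hence (11) gives $\operatorname{Var}_{\bar k}\chi\le e^{-\varepsilon N/2}\bar k(\chi)$. By (19), it follows that $n\bar k(\chi^2)\to0$.

We now use the martingale criterion of [DR]. Let $\Delta_j$ be the record of block $j$. Take a continuous, compactly supported $\Psi\ge0$ in the variables $(u,\Delta)$, with $u\in[0,\infty)$. Put
$$\Psi_j=\Psi(j/n,\Delta_j),\qquad U_j=\mathsf E[1-e^{-\Psi_j}\mid\text{the path up to the start of block }j].$$
Each $U_j$ is a function of the starting point of block $j$, bounded by $O(\chi)$, and only $O(n)$ of them are nonzero. By (18) and the spectral bound on $K$,
$$\sum_jU_j\to\iint(1-e^{-\Psi})\,du\,d\mathfrak m\ \text{ in }L^2,\qquad\sum_jU_j^2\to0\ \text{ in }L^1.$$

The partial products of $e^{-\Psi_j}/(1-U_j)$ form a mean-one martingale. It is bounded if stopped just before $\sum U_j$ exceeds its limit by one. Therefore
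$$\mathsf E\,e^{-\sum_j\Psi_j}\to\exp\Big(-\iint(1-e^{-\Psi})\,du\,d\mathfrak m\Big).$$
So the points $(j/n,\Delta_j)$ converge to a Poisson process with intensity $du\otimes\mathfrak m$. By (20), the clock $\sum_{j\le un}z_j$ converges to $S$ jointly with them.

Each $s_i$ almost surely lies in the interior of a jump interval of $S$. This proves (b) with $C_i$ replaced by the metabasin $C^*$ of the block covering $s_{i,N}t$. It also shows that each covering block spends time $o(t)$ outside its $C^*$, and that distinct covering blocks have indices differing by order $n$.

### Step 4. The position at a prescribed time

We claim that, for fixed $\iota>0$ and $D$, uniformly in $x\in\mathcal G$ and $s\ge\iota t$,
$$\mathsf P_x\big(s<\zeta,\ X_s\notin C(x)\big)\to0.\tag{21}$$
Write $C=C(x)$ and $u_s(y)=\mathsf P_x(X_s=y,s<\zeta)/w(y)$. Let $(\lambda_i,\psi_i)$ be the eigenpairs of $w^{-1}L$, orthonormal in $\ell^2(w)$. Then
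$$u_s(y)=\sum_ie^{-\lambda_is}\psi_i(x)\psi_i(y),\qquad G_x=\sum_i\frac{\psi_i(x)^2}{\lambda_i}.$$
So $u_s(x)$ decreases in $s$, and $\mathcal E(u_s,u_s)\le G_x/s^2$. Lemma 5(b) gives $|u_s(y)-u_s(x)|\le e^{-c_0N}/s$ on $C$. Thus
$$\mathsf P_x(X_s\in C,\ s<\zeta)=w(C)u_s(x)+o(1),$$
which is decreasing in $s$ up to $o(1)$. Average over $[s,s+\iota't]$ and use (15):
$$\mathsf P_x(X_s\in C,\ s<\zeta)\ge\mathsf P_x(\zeta>s+\iota't)-o(1)\ge\mathsf P_x(\zeta>s)-D\iota'-o(1).$$
Letting $\iota'\downarrow0$ proves (21).

Reversibility gives $\mathsf P_x(X_s=y)\le w(y)/w(x)$. Hence, by regularity of $x$,
$$\mathsf P_x\big(X_s\in C,\ |H(X_s)-hN|>2\gamma N\big)\le e^{\varepsilon N-\beta\gamma N}\to0.\tag{22}$$

Now fix a small error probability. By Step 3, we can choose $\iota>0$ so that, up to this error, each covering block has index at most $n/\iota$, has length at most $t/\iota$, and starts at least $3\iota t$ before its observation time.

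By the decomposition behind (17) and by (16),
$$n\,\mathsf E_{\bar k}\Big[e^{-z}\,t^{-1}\int_0^\zeta1\{X_s\notin\mathcal G\}\,ds\Big]\le\rho_D+o(1).$$
So we can choose $D$ such that, up to the same error, each covering block spends less than $\iota t$ outside $\mathcal G$. It then first hits $\mathcal G$ at a point $x$ at least $2\iota t$ before its observation time.

By (15), a block that hits $\mathcal G$ lasts a further time $t/D$ with probability at least $1/4$. By (19), the expected number of the first $n/\iota$ blocks that hit $\mathcal G$ is therefore bounded as $N\to\infty$. Apply the strong Markov property at their first hitting times, and use (15), (21) and (22). Outside a further event of probability $o(1)$, every covering block satisfies:

* $C^*=C(x)$;
* the observed position lies in $C(x)$;
* the value of $H$ at that position is $hN+o(N)$.

The error probability was arbitrary. With Lemma 5(a), this proves (a) and (b). It also proves (c) when $I_i=I_j$; for odd $p$ the signed overlap then tends to one.

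### Step 5. Different blocks

Keep $\iota$ and $D$ from Step 4. Let $tO_j(x)$ be the time that block $j$ spends at $x$. For $x\in\mathcal G$,
$$\mathsf EO_j(x)=\frac{w(x)}{t\,k(V)}\le\frac{(1+D)\pi(x)}n.$$
Since $\min\bar k\ge e^{-O(N)}$, the spectral bound gives $K^l(x,y)\le2\bar k(y)$ for $l\ge N$. Hence, by item 4 of Lemma 4,
$$\mathsf E\sum_{j+N<j'\le n/\iota}\ \sum_{\substack{x,y\in\mathcal G\\|q(x,y)|>\gamma}}O_j(x)O_{j'}(y)\le\frac{2(1+D)^2}{\iota^2}\,\pi\otimes\pi(|q|>\gamma)\to0.\tag{23}$$

Suppose two observed positions lie in different blocks and have $|q|>2\gamma$. Their metabasins have diameter at most $2N/p$, so every pair of points from the two has $|q|>\gamma$. On the events of Steps 3 and 4, the block indices differ by more than $N$, and each block spends at least $\iota t$ in $\mathcal G\cap C^*$. The sum in (23) is then at least $\iota^2$, which has probability $o(1)$. This proves (c) and completes the proof of Theorem 2. ∎
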